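# The Hermitian matrix model with an arbitrary analytic potential, and the phase transition of the fermionic matrix model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-$N$ asymptotics of the partition function of the Hermitian one-matrix model, including the multiplicative constant, for every real-analytic potential. No regularity is assumed: the equilibrium measure may have any number of cuts and any number of singular points of any type and order. The answer is a global theta factor times universal local Fredholm determinants. We also prove a double-scaling version. As an application we obtain the partition function of the Anninos–Silva fermionic matrix model in the 't Hooft limit at every temperature, including a third-order transition with a Tracy–Widom critical window.

## 1. Introduction and results

Dai, Ismail and Wang [DIW] found the large-$N$ asymptotics of the partition function of the Anninos–Silva model [AS] of $N\times L$ interacting fermions, with $L$ and $q$ fixed. The thermal phase transition of this model occurs in a different limit, with $L/N$ fixed and $q=e^{-t/N}$. There the partition function is a ratio of Hankel determinants
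$$D_N(V)=\det\Big(\int x^{i+j}e^{-NV(x)}dx\Big)_{i,j=0}^{N-1}=\frac1{N!}\int\prod_{i<j}(x_i-x_j)^2\prod_i e^{-NV(x_i)}dx_i .$$
At the transition the potential is singular, and the known theorems do not apply. We solve the underlying problem for all analytic potentials.

### 1.1 Setting and previous results

A *potential* is a real-analytic function $V$ on an open interval $\mathcal I\subseteq\mathbb R$ with $V(x)/\log(2+|x|)\to+\infty$ at both ends. We set $V=+\infty$ off $\mathcal I$. The energy
$$\mathcal E_V(\nu)=\int V\,d\nu-\iint\log|x-y|\,d\nu(x)d\nu(y)$$
has a unique minimizer $\mu$ among probability measures. Write $\mathcal E(V)$ for the minimum. By [DKM], $\mu$ is supported on finitely many *bands*, $J=\bigcup_{j=1}^m[a_j,b_j]$, and
$$d\mu=\tfrac1{2\pi i}\,h\sqrt R_+\,dx,\qquad R(z)=\prod_j(z-a_j)(z-b_j),$$
with $h$ analytic and $\sqrt R\sim z^m$ at infinity. For a constant $\lambda$, the effective potential
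$$\varphi(x)=V(x)-2\int\log|x-y|\,d\mu(y)-\lambda$$
is nonnegative and vanishes on $J$.

Let $\mathcal P$ be the finite set of *marked points*: the edges $a_j,b_j$ and the zeros of the density in the interior of $J$. Define the *local phase* at $p$ as follows.

* At an edge, $\Phi_p(u)=\varphi(p\pm u)$, where $u>0$ points out of $J$, and $\beta_p=3/2$.
* At an interior point, $\Phi_p(u)=2\pi\int_p^{p+u}d\mu$, and $\beta_p=1$.

Since $\mu\ge0$ and $\varphi\ge0$,
$$\Phi_p(u)=c_p\,u^{2k_p+\beta_p}(1+O(u)),\qquad c_p>0,\quad k_p\in\{0,1,2,\dots\}.$$
Zeros of $\varphi$ off $J$ are *exterior singular points*. The potential is *regular* if there are none and all $k_p=0$. Otherwise it is *singular*.

Put $\Omega_j=\mu[a_{j+1},\infty)$ for $1\le j<m$, and
$$G_N=\frac{\theta(N\Omega)}{\theta(0)}\left(\frac{\prod_{i<j}(a_j-a_i)(b_j-b_i)}{\prod_{i,j}|b_j-a_i|}\right)^{1/8}.$$
Here $\theta$ is the Riemann theta function of $w^2=R(z)$, with $A$-cycles around the gaps as in [CFWW]. If $m=1$, then $\theta\equiv1$.

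For regular potentials the problem was settled for one band in [EM, BI, BG, BWW, Ch], and for several bands in [BG, CGM, CFWW]. The final form is due to Charlier, Fahs, Webb and Wong ([CFWW, Theorem 1.1], with [Ch, Theorem 1.1] for $m=1$):
$$D_N(V)\sim(2\pi)^Ne^{-N^2\mathcal E(V)}\,G_N\prod_{p\text{ edge}}2^{1/8}e^{\zeta'(-1)/2}\big(\tfrac34Nc_p\big)^{-1/24}.\tag{1.1}$$

For singular potentials, asymptotics of this precision were known in two cases.

* Bleher and Its [BI] treated the quartic $x^4/4-x^2$ and a one-parameter deformation of it, and found a Tracy–Widom factor.
* Dai, Du and Lu [DDL] treated even one-band potentials whose only singular points are the two edges, under additional hypotheses on a deformation to the Gaussian potential.

### 1.2 The main theorem

In Section 2 we attach a positive number $\mathcal T(\phi)$, given by an explicit Fredholm determinant, to each *phase* $\phi(s)=s^\beta Q(s)$. Here $\beta\in\{3/2,1\}$, and $Q$ is a real polynomial of even degree with positive leading coefficient. Set
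$$C_k=\mathcal T(s^{2k+3/2}),\qquad B_k=\mathcal T(s^{2k+1}).$$

**Theorem 1.** *For every potential $V$, as $N\to\infty$,*
$$D_N(V)\sim(2\pi)^Ne^{-N^2\mathcal E(V)}\;G_N\prod_{p\text{ edge}}C_{k_p}\,(Nc_p)^{-\frac1{8(4k_p+3)}}\prod_{p\in\mathcal P\text{ interior}}B_{k_p}.$$

Thus only edges affect the power of $N$, each interior zero contributes a universal constant, and exterior singular points contribute nothing. The constant $B_1=F_{\rm TW}(0)$ is the value at $0$ of the GUE Tracy–Widom distribution [TW]. For $k>1$, $B_k$ is the corresponding value of the higher-order distribution studied in [CCG].

The theorem extends to double-scaling limits. Call $(V_N,\nu_N)$ a *scaling sequence for $V$* if the $V_N$ are potentials and the following hold.

**(H1)** $\nu_N=\frac1{2\pi i}h_N\sqrt R_+\,dx$ is a real signed measure on $J$ that gives each band the same mass as $\mu$. The functions $V_N,h_N$ are analytic in a fixed complex neighbourhood of $J$, where $h_N\to h$ uniformly.

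**(H2)** For some constant $\lambda_N$, the function $\varphi_N=V_N-2\int\log|\cdot-y|\,d\nu_N(y)-\lambda_N$ vanishes on $J$. Outside any given neighbourhood of $J$, we have $\varphi_N\ge c\min\{\varphi,\log(2+|x|)\}$ for some $c>0$ and all large $N$.

**(H3)** For $p\in\mathcal P$, the local phase $u^{\beta_p}\sum_jd_ju^j$ of $(V_N,\nu_N)$ satisfies $d_j=O(N^{-(2k_p-j)/(2k_p+\beta_p)})$ for $j<2k_p$.

Write $\phi_{p,N}(u)=u^{\beta_p}\sum_{j\le2k_p}d_ju^j$ for the truncated local phase.

**Theorem 2.** *For every scaling sequence,*
$$D_N(V_N)\sim(2\pi)^Ne^{-N^2\mathcal E_{V_N}(\nu_N)}\;G_N\prod_{p\in\mathcal P}\mathcal T(N\phi_{p,N}).$$

Since $\nu_N$ may be negative in places, this covers both sides of a transition. For $m=1$, keeping $J$ and its mass fixed is only an affine normalization. For $m>1$ it restricts the perturbations allowed.

### 1.3 The fermionic matrix model

Normalized to equal $2^{NL}$ at infinite temperature, the Anninos–Silva partition function is
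$$Z_{N,L}=\frac{\int_{\mathbb R^N}\prod_{i<j}\sinh^2\frac{\mu_i-\mu_j}2\prod_i\big(2\cosh\frac{\mu_i}2\big)^Le^{-L\tilde\gamma\mu_i^2}d\mu_i}{\int_{\mathbb R^N}\prod_{i<j}\sinh^2\frac{\mu_i-\mu_j}2\prod_ie^{-L\tilde\gamma\mu_i^2}d\mu_i}.$$
With $q=e^{-1/(2\tilde\gamma L)}$, it equals $q^{N^2L+3NL^2/8}\widehat Z_{L\times N}$, where $\widehat Z_{L\times N}$ is the Wronskian of Stieltjes–Wigert polynomials in [T, DIW].

Fix $\alpha=L/N>0$ and put $t=1/(2\alpha\tilde\gamma)$. The substitution $y=\tanh(\mu/2)$ gives exactly
$$Z_{N,L}=2^{NL}\frac{D_N(V_{t,\alpha})}{D_N(V_{t,0})},\qquad V_{t,\alpha}(y)=\frac2t\operatorname{artanh}^2y+\Big(1+\frac\alpha2\Big)\log(1-y^2),\tag{1.2}$$
with $\mathcal I=(-1,1)$. Write $\ell=-\log\cos\omega$, and define $\omega=\omega(t)\in(0,\pi/2)$ by
$$t\,(2+\alpha-\alpha\cos\omega)=4\ell .\tag{1.3}$$
On $|y|\le b=\sin\omega$ define the signed measure
$$d\nu_t=\frac1{2\pi(1-y^2)}\Big[\frac4t\arctan\frac{\sqrt{b^2-y^2}}{\cos\omega}-\alpha\sqrt{b^2-y^2}\Big]dy .\tag{1.4}$$
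Put
$$f(t)=\alpha\log2+\mathcal E(V_{t,0})-\mathcal E(V_{t,\alpha}),\qquad \Pi(t)=\Big(\frac{e^{t/2}(e^t-1)}{\tan^2\omega\,(\sec\omega-\alpha t/4)}\Big)^{1/12}.$$
Let $f_1(t)$ be the real-analytic function obtained from $f$ by replacing $\mathcal E(V_{t,\alpha})$ with $\mathcal E_{V_{t,\alpha}}(\nu_t)$.

**Theorem 3.** *The equation $\cos\omega+\ell\sin\omega/\omega=1+2/\alpha$ has a unique root $\omega_c\in(0,\pi/2)$. At $\omega=\omega_c$ set*
$$t_c=\frac{4\omega}{\alpha\sin\omega},\qquad\kappa=\Big(\sin\omega-\frac{\ell\cos\omega}\omega\Big)\Big(\frac{2\alpha^2\omega\sin\omega}{\omega-\sin\omega\cos\omega}\Big)^{1/3}>0.$$
*Then the following hold, with $N\to\infty$ and $L=\alpha N$ in (a)–(c).*

*(a) For $t<t_c$, we have $f=f_1$ and $Z_{N,L}\sim\Pi(t)\,e^{N^2f(t)}$.*

*(b) For $t=t_c(1-x\kappa^{-1}N^{-2/3})$, uniformly for bounded real $x$,*
$$Z_{N,L}\sim\Pi(t_c)\,e^{N^2f_1(t)}\,F_{\rm TW}(x).$$

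*(c) For $t>t_c$, the potential $V_{t,\alpha}$ is regular with two bands, described by (5.2)–(5.3). Hence $Z_{N,L}\sim\Pi_\pm(t)N^{-1/12}e^{N^2f(t)}$, where $\pm=(-1)^N$ and $\Pi_\pm$ is given by Theorem 1 with $\Omega=1/2$.*

*(d) The transition is of third order: $f_1(t)-f(t)\sim\frac{\kappa^3}{12}(t/t_c-1)^3$ as $t\downarrow t_c$.*

The transition was predicted in [AS]. Sempé and Silva [SS] studied it by saddle-point methods and found the one-band density and the critical line. Our critical value $\tilde\gamma_c=\sin\omega_c/(8\omega_c)$ agrees with their value $0.08005$ at $\alpha=1$.

**Method.** As in earlier work, we integrate a differential identity along a path of potentials. We choose the path so that the support and the masses between marked points stay fixed. The derivative then localizes at the marked points. After rescaling, the local problems range over a compact family, so a single estimate covers the whole passage from singular to regular.

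## 2. Local tau functions

Write $\langle s\rangle=(1+|s|^2)^{1/2}$, $\sigma_3=\operatorname{diag}(1,-1)$ and $\sigma=E_{12}-E_{21}$, where the $E_{ij}$ are the matrix units. Fix a bound $n$ for $\deg Q$ and an angle $0<\epsilon<\pi/(2n+4)$. Contours are oriented from left to right. There are two geometries.

**Edge ($\beta=3/2$).** The band is $(-\infty,0)$. The contour $\Gamma$ consists of the ray $(0,\infty)$, on which we put $\chi=1$ and $E=E_{12}$, and the two rays $\arg s=\pm(\pi-\epsilon)$, on which $\chi=-1$ and $E=E_{21}$. Put
$$\Psi_\infty(s)=s^{-\sigma_3/4}\tfrac1{\sqrt2}\begin{pmatrix}1&i\\i&1\end{pmatrix}.$$

**Interior ($\beta=1$).** The band is $\mathbb R$ and $\Gamma=\Gamma_+\cup\Gamma_-$. Here $\Gamma_+$ is a smooth curve in the open upper half-plane that agrees with the rays $\arg s=\epsilon,\pi-\epsilon$ for $|s|\ge1$, and $\Gamma_-$ is its complex conjugate. On $\Gamma_\pm$ put $\chi=\mp i$ and $E=E_{21}$. Put $\Psi_\infty=I$ above $\mathbb R$ and $\Psi_\infty=\sigma^{-1}$ below.

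For a function $v$ on $\Gamma$, **Problem $(v)$** asks for a locally bounded matrix $\Psi$, analytic off $\Gamma$ and the band, such that
$$\Psi_+=\Psi_-(I+vE)\text{ on }\Gamma,\qquad\Psi_+=\Psi_-\sigma\text{ on the band},\qquad\Psi=(I+O(1/s))\Psi_\infty\text{ at }\infty.$$
A solution is unique and has determinant $1$. A phase $\phi$ gives the exponentially decaying datum $v=e^{-\chi\phi}$.

We use the following result of Claeys [Cl, §2.1], which rests on the vanishing lemma of [DKMVZ]: *Problem $(e^{-\chi\phi})$ is solvable for every edge phase $\phi$.* A real affine change of variable puts $\phi$ in the normalization used there. Degree $0$ is the classical Airy problem.

In the edge case $\Psi e^{-\phi\sigma_3/2}$ has constant jumps, and in each sector it is the restriction of an entire function. Hence $\Psi$ is $C^{1,1/2}$ up to the boundary of each sector, including the vertex. In both geometries the rays can be rotated slightly, so the asymptotics at infinity may be differentiated.

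Write $E=\mathbf a\mathbf b^T$ with standard basis vectors $\mathbf a,\mathbf b$. Neither $\Psi\mathbf a$ nor $\mathbf b^T\Psi^{-1}$ jumps across $\Gamma$. A solution of Problem $(v)$ therefore defines a kernel on $\Gamma$:
$$\mathsf K_v(s,s')=\frac{\mathbf b(s')^T\Psi(s')^{-1}\Psi(s)\mathbf a(s)}{2\pi i\,(s-s')},\qquad \mathsf K_v(s,s)=\frac{\operatorname{tr}(\Psi^{-1}\Psi'E)}{2\pi i}.$$

In the edge case let $v_0$ be the datum of $\frac43s^{3/2}$, so that $\mathsf K_{v_0}$ is explicit in Airy functions, and let $\gamma=2^{1/8}e^{\zeta'(-1)/2}$. In the interior case let $v_0=0$, whose solution is $\Psi_\infty$, and let $\gamma=1$. Define
$$\mathcal T(\phi)=\gamma\det\big(1+\mathsf K_{v_0}\,(e^{-\chi\phi}-v_0)\big).\tag{2.1}$$

The determinant is the Fredholm series on $\Gamma$ with respect to $ds$. Its kernel is $O(\langle s\rangle^{1/4}e^{-c|s'|})$, including at the vertex, where $v-v_0=O(|s'|^{3/2})$. So the series converges by Hadamard's inequality, and it is continuous along any segment joining two phases of the same type. By Cauchy's theorem it does not depend on the choice of $\Gamma$.

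**Lemma 4.**

*(i) For every phase $\phi$, Problem $(e^{-\chi\phi})$ is solvable and $\mathcal T(\phi)>0$. Along a smooth curve of phases of fixed degree,*
$$\partial\log\mathcal T=\frac1{2\pi i}\int_\Gamma\operatorname{tr}(\Psi^{-1}\Psi'E)\,\partial v\,ds.\tag{2.2}$$

*(ii) For edge phases, $\mathcal T(\phi(\cdot/r))=r^{1/16}\,\mathcal T(\phi)$ for all $r>0$.*

*(iii) For interior phases, $\mathcal T(\phi)=\det(1-\mathsf A\mathsf A^*)$, where $\mathsf A$ is the operator on $L^2(0,\infty)$ with kernel*
$$\mathsf A(x,y)=\frac1{2\pi}\int_{\Gamma_+}e^{i\phi(s)+i(x+y)s}ds .$$
*In particular $\mathcal T(\phi(\cdot/r))=\mathcal T(\phi)$, $\ \mathcal T(cs)=1$, and $\mathcal T(s^3/3+xs)=F_{\rm TW}(x)$.*

The one-form (2.2) is that of Malgrange and Bertola [Be]. The exponent $1/16$ is the dimension of the twist field that physicists attach to an edge [DST].

*Proof.* We use the theory of integrable operators [IIKS]. Suppose Problem $(v)$ has a solution $\Psi$, and let $\Psi_0$ solve Problem $(v_0)$. Put $w=v-v_0$ and $X=\Psi\Psi_0^{-1}$. Then $X-I$ is the Cauchy transform of $w\Psi E\Psi_0^{-1}$. Partial fractions give
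$$(\mathsf K_{v_0}w\mathsf K_v)(s,s')=\frac{\mathbf b(s')^T\Psi(s')^{-1}[X(s')-X(s)]\Psi_0(s)\mathbf a(s)}{2\pi i(s-s')}=(\mathsf K_{v_0}-\mathsf K_v)(s,s').$$
Hence $(1+\mathsf K_{v_0}w)(1-\mathsf K_vw)=1$. So $\mathcal T\neq0$ and $\partial\log\mathcal T=\operatorname{tr}(\mathsf K_v\,\partial v)$, which is (2.2). Conversely, if the determinant is nonzero, then Problem $(v)$ is solvable [IIKS].

*Interior case.* The kernel $\mathsf K_0$ vanishes when both points lie on the same curve. For $s_\pm\in\Gamma_\pm$, taken in either order, it equals
$$\frac1{2\pi i(s_+-s_-)}=-\frac1{2\pi}\int_0^\infty e^{ix(s_+-s_-)}dx .$$
Taking the block determinant and permuting factors cyclically gives (iii). If $\phi=cs$, then $\mathsf A=0$.

If $\deg\phi\ge3$, then $\mathsf A$ is the compression to $(0,\infty)$ of a unitary operator $\mathsf U$ on $L^2(\mathbb R)$, because $|e^{i\phi}|=1$ on $\mathbb R$. For $F\in L^2(0,\infty)$, the contour integral shows that $\mathsf UF$ is entire. It therefore cannot vanish on $(-\infty,0)$ unless $F=0$. Since $\mathsf A$ is Hilbert–Schmidt, it follows that $\|\mathsf A\|<1$. Thus $\mathcal T>0$ and the problem is solvable.

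*Edge case.* Solvability was quoted above. The symmetry $\overline{\Psi(\bar s)}=\sigma_3\Psi(s)\sigma_3$ makes (2.2) real. Following the segment from $\frac43s^{3/2}$ to $\phi$ gives $\mathcal T(\phi)>0$.

For (ii), let $\mathsf q=\frac12\operatorname{tr}(\Psi^{-1}\Psi')^2$. This function is bounded at $0$ and has no jump on the band. Since $E^2=0$, its jump on $\Gamma$ is $v'\operatorname{tr}(\Psi^{-1}\Psi'E)$. At infinity, $\mathsf q=\frac1{16}s^{-2}+O(s^{-3})$. Write $\mathsf q$ as the Cauchy transform of its jump and compare coefficients of $s^{-2}$:
$$-\frac1{2\pi i}\int_\Gamma s\,v'\operatorname{tr}(\Psi^{-1}\Psi'E)\,ds=\frac1{16}.$$
By (2.2), the left side is $r\partial_r\log\mathcal T(\phi(\cdot/r))$ at $r=1$. This holds for every edge phase, and (ii) follows. ∎

We also need uniform stability. Given $C_*>0$, let $\mathcal K$ be the set of $\phi=s^\beta Q$ with $Q$ real, $\deg Q\le n$, coefficients bounded by $C_*$, and
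$$\operatorname{Re}\chi\phi\ge|s|/C_*-C_*\quad\text{on }\Gamma.$$
This set is compact. The inequality forces $Q$ to have even degree and positive leading coefficient, so every member is a phase.

Let $\|w\|$ be the largest $C^{1,1/2}$ norm of $\langle s\rangle^4w$ on the curves of $\Gamma$. In the edge case we use this norm only for functions with $w(0)=w'(0)=0$ on each ray.

**Lemma 5.** *There are $\varepsilon_0,C>0$, depending only on $\mathcal K$, with the following property. Let $\phi\in\mathcal K$ have datum $v$ and solution $\Psi$, and let $\|\hat v-v\|\le\varepsilon_0$. Then Problem $(\hat v)$ has a solution $\hat\Psi$, and up to the contour*
$$|\hat\Psi|+|\hat\Psi'|\le C\langle s\rangle^{1/4},\qquad|\hat\Psi-\Psi|+|\hat\Psi'-\Psi'|\le C\|\hat v-v\|\langle s\rangle^{1/4}.$$
*Moreover, $|\hat\Psi\Psi_\infty^{-1}-I|\le C/|s|$ for $|s|\ge1$.*

*Proof.* Fix $\phi_*\in\mathcal K$, with datum $v_*$ and solution $\Psi_*$. Writing $\hat\Psi=X\Psi_*$ turns the problem into
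$$X=I+\mathcal C(X_-F),\qquad F=(\hat v-v_*)\Psi_*E\Psi_*^{-1},$$
where $\mathcal C$ is the Cauchy transform on $\Gamma$.

If $X_-$ is $C^{1,1/2}$ on each curve, so is $\langle s\rangle^3X_-F$. In the edge case this function vanishes with its derivative at the vertex, so it extends by zero from each ray to a $C^{1,1/2}$ function on a full line. By the Plemelj–Privalov theorem, $\mathcal C(X_-F)$ and $s\,\mathcal C(X_-F)$ are bounded in $C^{1,1/2}$, on the closure of each component of $\mathbb C\setminus\Gamma$, by $C\|\hat v-v_*\|\,\|X_-\|_{C^{1,1/2}}$.

The Neumann series therefore gives a solution, Lipschitz in $\hat v$, on a ball around $v_*$. The map $\phi\mapsto v-v_0$ is continuous from $\mathcal K$ to the norm $\|\cdot\|$. Finitely many of the half-size balls thus cover all data from $\mathcal K$, and the lemma follows. ∎

## 3. The comparison theorem

For a member $(V_N,\nu_N)$ of a scaling sequence, write $\mathcal D(V_N)=e^{N^2\mathcal E_{V_N}(\nu_N)}D_N(V_N)$.

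**Proposition 6.** *Let $(V^0_N,\nu^0_N)$ be a scaling sequence for a potential with support $J$ and marked set $\mathcal P$. Let $(V^1_N,\nu^1_N)$ be a scaling sequence of polynomials for a regular polynomial potential with the same support. Assume that $\nu_N^0$ and $\nu_N^1$ give the same mass to each component of $J\setminus\mathcal P$.*

*For $p\in\mathcal P$, let $\phi^0_p$ be the truncated local phase of the first sequence, and let $\phi^1_p$ be the leading monomial, of order $u^{\beta_p}$, of the local phase of the second. Then for some $c>0$,*
$$\frac{\mathcal D(V_N^0)}{\mathcal D(V_N^1)}=\prod_{p\in\mathcal P}\frac{\mathcal T(N\phi_p^0)}{\mathcal T(N\phi_p^1)}\,\big(1+O(N^{-c})\big).$$

*Proof.* Drop the index $N$, and let $\mathcal I$ be the interval of $V^0$. For $0\le\tau\le1$ put $V_\tau=(1-\tau)V^0+\tau V^1$ on $\mathcal I$. Interpolate $\nu_\tau,\varphi_\tau,\lambda_\tau$ linearly as well. A dot denotes $\partial_\tau$. Constants $c,C>0$ are independent of $N$ and $\tau$.

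### Step 1. Local scales

Fix $p\in\mathcal P$, and write $n=2k_p$ and $\beta=\beta_p$. Let $\Phi^0_p,\Phi_p^1$ be the full local phases. Put
$$\Phi_\tau=N\big((1-\tau)\Phi_p^0+\tau\Phi_p^1\big),\qquad\phi_\tau=N\big((1-\tau)\phi_p^0+\tau\phi_p^1\big),$$
$$\Lambda(x)=Nx^\beta\big((1-\tau)x^n+\tau\big).$$
Define $r=r(N,\tau)$ by $\Lambda(r)=1$. Then
$$r\le r_0:=N^{-1/(n+\beta)},\qquad Nr^\beta\le\eta_\tau:=\min(N,1/\tau),$$
and $\Lambda(r|s|)$ is a convex combination of $|s|^{n+\beta}$ and $|s|^\beta$.

By (H3), $N\phi_p^0(r_0s)$ has bounded coefficients. By (H1), its leading coefficient is bounded below, and so is the coefficient of $\phi^1_p$. Hence $\phi_\tau(rs)$ has bounded coefficients and
$$\operatorname{Re}\chi\phi_\tau(rs)\ge c\Lambda(r|s|)-C\qquad(s\in\Gamma).\tag{3.1}$$
So all the phases $\phi_\tau(r\,\cdot)$ lie in one compact set $\mathcal K$.

Taylor's theorem gives $|\Phi_\tau(u)-\phi_\tau(u)|\le C|u|\Lambda(|u|)$ for small complex $u$. Fix $\delta>0$ so small that, for $|u|\le4\delta$, this error is at most half the main term in (3.1). Put
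$$v(s)=e^{-\chi\phi_\tau(rs)},\qquad\hat v(s)=\psi(r|s|)\,e^{-\chi\Phi_\tau(rs)},$$
where $\psi$ is a smooth cutoff equal to $1$ on $[0,2\delta]$ and to $0$ beyond $3\delta$. These bounds and Cauchy's estimates give
$$\|\hat v-v\|\le Cr.\tag{3.2}$$

Derivatives in $\tau$ are always taken at fixed $u=rs$. Both $\dot\Phi_\tau(rs)$ and $\dot\phi_\tau(rs)$ are $O(\eta_\tau\langle s\rangle^{n+2})$, and their difference is $O(r\eta_\tau\langle s\rangle^{n+3})$. Therefore
$$|\dot v|\le C\eta_\tau e^{-c|s|}\ \text{ on }\Gamma,\qquad|\dot{\hat v}-\dot v|\le Cr\eta_\tau e^{-c|s|}\ \text{ for }r|s|\le\delta.\tag{3.3}$$

Let $U_p$ be the disc of radius $\delta$ about $p$. Take such discs also about the exterior singular points, with $\delta$ small enough that the discs are well separated and the exterior ones stay away from $J$.

### Step 2. Opening lenses

We follow [DKMVZ]. Let $Y$ solve the Riemann–Hilbert problem of [FIK]:
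$$Y_+=Y_-(I+e^{-NV_\tau}E_{12})\ \text{ on }\mathcal I,\qquad Y=(I+O(1/z))z^{N\sigma_3}.$$
Put
$$g(z)=\int\log(z-x)\,d\nu_\tau(x),\qquad\xi=V_\tau-2g-\lambda_\tau,\qquad T=e^{N\lambda_\tau\sigma_3/2}\,Y\,e^{-N(g+\lambda_\tau/2)\sigma_3}.$$
On the real line $N\xi_\pm=N\varphi_\tau\mp2i\vartheta$, where $\vartheta(x)=\pi N\nu_\tau(x,\infty)$.

Join the two edges of each band by an upper and a lower *lip*. Inside the disc of a marked point, the lips follow the non-real curves of $p+r\Gamma$, reflected at a left edge. In particular they pass above and below the interior marked points. Outside the discs they are fixed arcs on which $\operatorname{Re}\xi\le-c$. Such arcs exist by (H1): for both limiting potentials, $\operatorname{Re}\xi<0$ just off the points of positive density, and in the thin sectors between $J$ and the rays.

Put $S=T(I\mp e^{N\xi}E_{21})$ in the upper and lower lenses respectively, and $S=T$ elsewhere. The jumps of $S$ are
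$$\sigma\ \text{ on }J,\qquad I+e^{N\xi}E_{21}\ \text{ on the lips},\qquad\begin{pmatrix}e^{-2i\vartheta}&e^{-N\varphi_\tau}\\0&e^{2i\vartheta}\end{pmatrix}\ \text{ on }\mathbb R\setminus J.$$

Near a real point $p$ that is marked or lies off $J$, write $\tilde F=Fe^{\pm i\vartheta(p)\sigma_3}$ for $\pm\operatorname{Im}z>0$. By the hypothesis on masses, **$\vartheta(p)$ does not depend on $\tau$.**

At a right edge or an interior marked point, $\tilde S(p+rs)$ has exactly the jumps of Problem $(\hat v)$ for $r|s|<\delta$. At a left edge the same holds for $\sigma_3\tilde S(p-rs)\sigma_3$. This reflection preserves the integrals below, so left edges need no separate treatment.

### Step 3. An exact differential identity

Let $K(x)$ be the one-point function of the ensemble with potential $V_\tau$. Subscripts $1,2$ denote columns. The Christoffel–Darboux formula gives
$$2\pi iK=e^{-NV_\tau}\det[Y_1,Y_1'],\qquad\det[Y_1,Y_2'](z)=\int\frac{K(x)\,dx}{x-z}.$$
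Put $\varsigma=K\,dx-N\nu_\tau$, a measure of total mass zero. Then
$$\det[T_1,T_2'](z)=\int\frac{d\varsigma(x)}{x-z},\qquad2\pi iK=e^{-N\varphi_\tau}\det[\tilde S_1,\tilde S_1']\ \text{ on }\mathcal I\setminus J.\tag{3.4}$$
Since $\varphi_\tau=0$ on $J$, we have $\partial_\tau\mathcal E_{V_\tau}(\nu_\tau)=\int\dot V\,d\nu_\tau$. Hence $\partial_\tau\log\mathcal D(V_\tau)=-N\int\dot V\,d\varsigma$ for $0<\tau<1$.

The measure $\dot\nu$ has zero mass on each band. So $\dot g$ is analytic off $J$ and is $O(1/z)$ at infinity, and $\dot\xi$ vanishes to order at least $3/2$ at the edges. Let $\oint$ denote counterclockwise integration around the lenses. For every $x\in\mathcal I$ other than an edge, Cauchy's formula gives
$$\frac1{2\pi i}\oint\frac{\dot\xi(z)}{z-x}\,dz=\dot V(x)-\dot\lambda-\dot\varphi(x).$$
Integrating against $\varsigma$, we obtain
$$\int\dot V\,d\varsigma=\int_{\mathcal I\setminus J}\dot\varphi K\,dx-\frac1{2\pi i}\oint\dot\xi\det[T_1,T_2']\,dz.$$

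In the upper and lower lenses,
$$\det[T_1,T_2']=\det[S_1,S_2']\pm e^{N\xi}\det[S_2,S_2'].$$
Both $\dot\xi$ and $\det[S_1,S_2']$ change sign across $J$, the latter because $\det S=1$. Their product is therefore analytic inside each lens and integrates to zero. This leaves
$$\partial_\tau\log\mathcal D(V_\tau)=-N\int_{\mathcal I\setminus J}\dot\varphi K\,dx-\frac N{2\pi i}\int_{\rm lips}\dot\xi\,e^{N\xi}\det[S_2,S_2']\,dz.\tag{3.5}$$

Use (3.4) and the fact that $\vartheta(p)$ is independent of $\tau$. The part of (3.5) within distance $\delta/2$ of a marked point $p$ is then
$$\frac1{2\pi i}\int_{u\in r\Gamma,\ |u|<\delta/2}\operatorname{tr}\big(\tilde S^{-1}\tilde S'E\big)(p+u)\;\dot{\hat v}\;du.\tag{3.6}$$

### Step 4. A uniform parametrix

Let $M$ be the usual outer parametrix [DKMVZ, KM]. It has jumps $\sigma$ on $J$ and $e^{-2i\vartheta\sigma_3}$ on the gaps, tends to $I$ at infinity, and has determinant $1$. It has at most fourth-root singularities at the edges. Away from the edges it is bounded uniformly in the real constants $\vartheta$.

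Put $P=M$ outside the discs. At a marked point, with $u=z-p$, define
$$\tilde P=\mathcal H(z)\,r^{-\sigma_3/4}\,\hat\Psi(u/r),\qquad\mathcal H=\tilde M\,\Psi_\infty(u)^{-1}.$$
The factor $r^{-\sigma_3/4}$ is omitted at interior points. The solution $\hat\Psi$ exists by (3.2) and Lemma 5.

The matrix $\mathcal H$ has no jump and its singularity at $p$ is removable. By the maximum principle it is uniformly bounded in $U_p$. Lemma 5 then gives
$$PM^{-1}=I+O(r^{1/2})\qquad(\delta/4\le|u|\le\delta).$$

At an exterior singular point $p$, put $\tilde P=\tilde M\big(I+\mathcal C(\psi_pe^{-N\varphi_\tau})E_{12}\big)$. Here $\mathcal C$ is the Cauchy transform on $\mathbb R$, and $\psi_p$ is a smooth cutoff supported in $|x-p|<\delta/2$ and equal to $1$ near $p$. The first column of $P$ is that of $M$. By (H2), $\varphi_\tau\ge c\varphi$ near $p$, and $\varphi$ has a zero of finite order. Hence $PM^{-1}=I+O(N^{-c})$ on $\partial U_p$.

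Now $\mathcal R=SP^{-1}$ is analytic in the discs of the marked points. Its jumps lie on a fixed contour $\Sigma$ and equal $I+O(N^{-c})$ in $L^2\cap L^\infty$. Off the circles they are exponentially close to $I$, by (H2) and the choice of lips. The $L^2$ small-norm theorem [DKMVZ] represents $\mathcal R-I$ as the Cauchy transform of a function with $L^2$ norm $O(N^{-c})$. In particular,
$$|\mathcal R(z)-I|\le C\operatorname{dist}(z,\Sigma)^{-1/2}.\tag{3.7}$$

### Step 5. Evaluating the identity

*Near a marked point.* For $|u|\le\delta/2$, the matrix $\mathcal R\mathcal H$ is analytic, has determinant $1$, and is bounded together with its derivative. Thus, with $s=u/r$,
$$\tilde S^{-1}\tilde S'\,du=\Big(\hat\Psi^{-1}\hat\Psi'+r\,\hat\Psi^{-1}r^{\sigma_3/4}O(1)r^{-\sigma_3/4}\hat\Psi\Big)ds=\Big(\Psi^{-1}\Psi'+O\big(r^{1/2}\langle s\rangle^{1/2}\big)\Big)ds.$$
Here $\Psi$ solves Problem $(v)$, and we used Lemma 5 and (3.2). By (3.3), the integral (3.6) equals
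$$\frac1{2\pi i}\int_\Gamma\operatorname{tr}(\Psi^{-1}\Psi'E)\,\dot v\,ds+O(r_0^{1/2}\eta_\tau)=\partial_\tau\log\mathcal T(\phi_\tau)+O(r_0^{1/2}\eta_\tau).$$
The equality is (2.2) with $r$ frozen: by Lemma 4, a fixed rescaling changes $\log\mathcal T$ only by a constant. Since $\int_0^1\eta_\tau\,d\tau=1+\log N$, the error integrates to $O(N^{-c})$.

*Away from the marked points.* Consider a point of the contour in (3.5) at distance at least $\delta/2$ from $\mathcal P$. The relevant column is $\tilde S_1$ on the real line and $S_2$ on a lip. This column has no jump there, so it is analytic in a disc of fixed radius.

In that disc the column equals $\mathcal R$ times a bounded vector. The bound (3.7) is locally integrable with respect to area. The mean value property therefore bounds the column, and then its derivative, uniformly.

It follows that these parts of the lips contribute $O(e^{-cN})$, and that
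$$K(x)\le Ce^{-N\varphi_\tau(x)}\tag{3.8}$$
on the remaining part of the real line. Since $\varphi_\tau$ is affine in $\tau$,
$$\int_0^1N|\dot\varphi|\,e^{-N\varphi_\tau}d\tau\le e^{-N\varphi_0}+e^{-N\varphi_1}.$$
By (H2), the integral of the right side over that part of the line is $O(N^{-c})$.

Integrating (3.5) over $0<\tau<1$ now proves the proposition with $V^1$ restricted to $\mathcal I$. The estimate (3.8), applied to $V^1$ on all of $\mathbb R$, shows that the probability of an eigenvalue outside $\mathcal I$ is $O(e^{-cN})$. The restriction can therefore be removed. ∎

## 4. Proof of Theorems 1 and 2

Let $(V_N,\nu_N)$ be a scaling sequence for $V$. We construct regular polynomial potentials with the same support and the same masses.

Let $\varpi$ be the monic polynomial whose zeros are the midpoints of the $m-1$ gaps. Let $\Delta_1,\dots,\Delta_d$ be the components of $J\setminus\mathcal P$ together with the halves of the gaps. We seek a polynomial $F_N$, positive on $\mathbb R$, with
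$$\frac1{2\pi}\int_{\Delta_j}F_N\,|\varpi\sqrt R|\,dx=\begin{cases}\nu_N(\Delta_j),&\Delta_j\subset J,\\1,&\text{otherwise.}\end{cases}\tag{4.1}$$

By Weierstrass approximation there are positive polynomials $F^{(1)},\dots,F^{(d)}$ for which the matrix $\frac1{2\pi}\int_{\Delta_j}F^{(i)}|\varpi\sqrt R|$ is as close to the identity as we like. To obtain them, approximate square roots of bump functions, square, and add a small constant. The right side of (4.1) converges to a vector with positive entries. Hence (4.1) has a solution $F_N=\sum_i t_{i,N}F^{(i)}$ with $t_{i,N}\to t_i>0$.

Put $h_N^1=F_N\varpi$, and define $V_N^1$ by letting $(V_N^1)'$ be the polynomial part of $h^1_N\sqrt R$ at infinity, with $V^1_N(0)=0$. Then $V_N^1$ has even degree and positive leading coefficient. The function $\frac12\big((V_N^1)'-h_N^1\sqrt R\big)$ is the Stieltjes transform of the probability measure $\nu^1_N=\frac1{2\pi}F_N|\varpi\sqrt R|\,dx$ on $J$.

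The corresponding effective potential has derivative $0$ on $J$ and $h_N^1\sqrt R$ off $J$. It rises on the first half of each gap and falls by the same amount on the second half. It also increases away from $J$ on the two unbounded components. Therefore $\nu_N^1$ is the equilibrium measure of $V_N^1$, and $V_N^1$ is regular. The same holds for the limit polynomial $V^1$, and $(V_N^1,\nu_N^1)$ is a scaling sequence for $V^1$.

Apply Proposition 6 twice. First compare $V_N$ with $V_N^1$. The interior factors for $V_N^1$ equal $1$ by Lemma 4(iii). Then compare $V_N^1$ with the fixed potential $V^1$; now only the edges are marked. We obtain
$$\frac{\mathcal D(V_N)}{\prod_{p\in\mathcal P}\mathcal T(N\phi_{p,N})}=\frac{\mathcal D(V^1)}{\prod_{p\text{ edge}}\mathcal T(Nc^1_pu^{3/2})}\big(1+O(N^{-c})\big),$$
where the $c_p^1$ are the edge coefficients of $V^1$.

By (2.1) and Lemma 4(ii),
$$\mathcal T(Nc\,u^{3/2})=2^{1/8}e^{\zeta'(-1)/2}\big(\tfrac34Nc\big)^{-1/24}.$$
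The potentials $V$ and $V^1$ have the same $J$ and $\Omega$. So (1.1) shows that the right side of the preceding comparison is asymptotic to $(2\pi)^NG_N$. This proves Theorem 2.

For Theorem 1, take $V_N=V$ and $\nu_N=\mu$. Then $N\phi_{p,N}(u)=(u/r)^{2k_p+\beta_p}$ with $r=(Nc_p)^{-1/(2k_p+\beta_p)}$. Lemma 4(ii) and (iii) give the stated factors. ∎

## 5. Proof of Theorem 3

Write $V=V_{t,\alpha}$, so that
$$(1-y^2)V'(y)=\tfrac4t\operatorname{artanh}y-(2+\alpha)y .$$
We verify candidate measures as follows. Suppose that $W=\frac12(V'-h\sqrt R)$ extends analytically to $\mathbb C\setminus J$, with $W\sim1/y$ at infinity. Then $W$ is the Stieltjes transform of $\frac1{2\pi i}h\sqrt R_+dy$. This measure has mass $1$, and its effective potential has derivative $0$ on $J$ and $h\sqrt R$ off $J$.

### One band: part (a)

Equation (1.3) defines an analytic increasing bijection $\omega\mapsto t$ from $(0,\pi/2)$ to $(0,\infty)$, because $dt/d\omega$ has the sign of $2+\alpha(1-\cos\omega-\ell\cos\omega)>0$.

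Take $R=y^2-b^2$, $X=\sqrt R/\cos\omega$ and
$$h_1(y)=\frac1{1-y^2}\Big(\frac4{t\cos\omega}\,\frac{\operatorname{artanh}X}X-\alpha\Big).\tag{5.1}$$
Then
$$2(1-y^2)W=\frac4t\log\frac{1+y}{\cos\omega+\sqrt R}-(2+\alpha)y+\alpha\sqrt R .$$
The right side is odd, analytic off $[-b,b]$, and asymptotic to $-2y$. By (1.3) it vanishes at $\pm1$. So the criterion applies, and the resulting measure is $\nu_t$ from (1.4).

Since $\operatorname{artanh}X/X=\int_0^1(1-x^2X^2)^{-1}dx$, the function $(1-y^2)h_1(y)$ is strictly increasing in $y^2\in[0,1)$. By (1.3), $h_1(0)=4\omega/(t\sin\omega)-\alpha$ has the sign of $1+2/\alpha-U(\omega)$, where
$$U(\omega)=\cos\omega+\frac{\ell\sin\omega}\omega,\qquad U'(\omega)=\frac{(\sin\omega-\omega\cos\omega)(\omega\tan\omega-\ell)}{\omega^2}>0.$$
The inequality uses $\ell=\int_0^\omega\tan x\,dx<\omega\tan\omega$. Thus $U$ increases from $1$ to $\infty$, so $\omega_c$ exists and is unique, and $h_1(0)$ has the sign of $t_c-t$.

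Consequently $\nu_t$ is the equilibrium measure for $t\le t_c$, and $V$ is regular for $t<t_c$. For $\alpha=0$ the potential is regular for every $t$, with $\cos\omega=e^{-t/2}$.

At both edges $c_p=\frac23\sqrt{2b}\,h_1(b)$. Hence $G_N\prod_pc_p^{-1/24}$ is a numerical constant times $(b^2h_1(b))^{-1/12}$, and
$$b^2h_1(b)=\tfrac4t\tan^2\omega\,(\sec\omega-\alpha t/4).$$
Theorem 1 and (1.2) give (a).

### The critical window: part (b)

Expand $2\pi\,d\nu_t/dy=\rho_0+\rho_2y^2+O(y^4)$, where $\rho_0=4\omega/t-\alpha\sin\omega$. Differentiating (1.3) gives
$$\frac{d\rho_0}{dt}=-\frac4{t^2}(\omega-\ell\cot\omega).$$
At $t=t_c$, formula (1.4) gives
$$\rho_2=\frac{\alpha(\omega-\sin\omega\cos\omega)}{2\omega\sin\omega}>0.$$
Therefore $\rho_0\rho_2^{-1/3}\sim\kappa(1-t/t_c)$ as $t\to t_c$.

Let $t-t_c=O(N^{-2/3})$, and rescale $y$ so that $\nu_t$ lives on the fixed interval $[-\sin\omega_c,\sin\omega_c]$. Rescaling does not change $\mathcal D$. The result is a scaling sequence for $V_{t_c,\alpha}$:

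* (H1) follows from (5.1).
* (H2) holds because $h_1$ is uniformly positive outside the band.
* (H3) holds at $0$ because $d_0=O(N^{-2/3})$ and $d_1=0$.

By Lemma 4(iii), the factor at $0$ in Theorem 2 is
$$\mathcal T\big(N(\rho_0u+\rho_2u^3/3)\big)=F_{\rm TW}\big(N^{2/3}\rho_0\rho_2^{-1/3}\big).$$
This proves (b) along every bounded sequence of values of $x$, and hence uniformly.

### Two bands: part (c)

Now let $R=(y^2-a^2)(y^2-b^2)$ with $0<a<b<1$, and put
$$h(y)=yH(y),\qquad H(y)=\frac4{t(1-y^2)}\int_1^\infty\frac{dx}{(x^2-y^2)\sqrt{R(x)}}.\tag{5.2}$$
Using $\operatorname{artanh}y=\int_1^\infty y(x^2-y^2)^{-1}dx$, we find
$$2(1-y^2)W=\frac{4y}t\int_1^\infty\frac{1-\sqrt{R(y)}/\sqrt{R(x)}}{x^2-y^2}\,dx-(2+\alpha)y .$$
The right side is analytic off $J$. The conditions at $\infty$ and at $\pm1$ are
$$A:=\int_1^\infty\frac{dx}{\sqrt{R(x)}}=\frac{\alpha t}4,\qquad B:=\int_1^\infty\frac{1-\sqrt{R(1)/R(x)}}{x^2-1}\,dx=\frac{(2+\alpha)t}4 .\tag{5.3}$$
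Since $H$ is even and positive on $(-1,1)$, any solution of (5.3) gives a regular equilibrium measure.

We show that a solution exists for $t>t_c$. The function $A$ is strictly increasing in $a$ and $b$, and along the diagonal $a=b$ it runs from $1$ to $\infty$. Since $\alpha t/4>\omega_c/\sin\omega_c>1$, the level curve $A=\alpha t/4$ starts on the diagonal, where $B/A=1$. Follow it with $a$ decreasing and $b$ increasing. There are two possibilities.

* If $b\to1$, then $B\to\infty$ by Fatou's lemma.
* Otherwise the curve reaches $a=0$ with $b=\sin\omega'<1$. Direct integration gives $A=\omega'/\sin\omega'$ and $B/A=U(\omega')$. Thus $\omega'>\omega_c$ and $B/A>1+2/\alpha$.

In either case $B/A=1+2/\alpha$ at an intermediate point of the curve. Part (c) follows from Theorem 1.

### The order of the transition: part (d)

Let $t\downarrow t_c$. Any limit point of $(a,b)$ has $b<1$, because $B$ stays bounded, and $a<b$, because $B/A=1+2/\alpha$. It solves (5.3) at $t_c$, where the equilibrium measure has one band. Hence $(a,b)\to(0,\sin\omega_c)$.

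On a fixed circle centred at $0$ with radius between $\sin\omega_c$ and $1$,
$$\frac{V'-2W}{\sqrt{y^2-b^2}}=H(y)\,y\sqrt{y^2-a^2}=H(y)\big(y^2-\tfrac12a^2\big)+O(a^4).\tag{5.4}$$
Put $\Xi(b)=\frac1{2\pi i}\oint yV'(y)(y^2-b^2)^{-1/2}dy$ on this circle. By (5.4), $\Xi(b)=2+O(a^4)$. The endpoint $b_1=\sin\omega(t)$ of $\nu_t$ satisfies $\Xi(b_1)=2$ and $\Xi'(b_1)=b_1h_1(b_1)$, which is bounded away from $0$. So $b-b_1=O(a^4)$.

Cauchy's formula applied to (5.4) now gives $h_1(y)=H(y)(y^2-\frac12a^2)+O(a^4)$ near $0$. In particular $\rho_0\sim-\frac12\rho_2a^2$. On the gap $|y|<a$,
$$2\pi\frac{d\nu_t}{dy}=\rho_2\big(y^2-\tfrac12a^2\big)+o(a^2),\qquad\varphi_\mu(y)\sim\frac{\rho_2}3(a^2-y^2)^{3/2},$$
where $\varphi_\mu$ is the effective potential of the equilibrium measure $\mu$.

The energy is quadratic, and each effective potential vanishes on the support of its own measure. Hence
$$f_1-f=\mathcal E_V(\mu)-\mathcal E_V(\nu_t)=\tfrac12\int\varphi_{\nu_t}\,d\mu-\tfrac12\int\varphi_\mu\,d\nu_t .$$
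The outer edges contribute $O(|b-b_1|^3)=O(a^{12})$. The gap gives
$$f_1-f\sim-\frac{\rho_2^2}{12\pi}\int_{-a}^a(a^2-y^2)^{3/2}\big(y^2-\tfrac12a^2\big)dy=\frac{\rho_2^2a^6}{96}\sim\frac{|\rho_0|^3}{12\rho_2}\sim\frac{\kappa^3}{12}\Big(\frac t{t_c}-1\Big)^3 .$$
This proves (d). ∎

## References

[AS] D. Anninos, G. A. Silva, *Solvable quantum Grassmann matrices*, arXiv:1612.03795.

[Be] M. Bertola, *The dependence on the monodromy data of the isomonodromic tau function*, Comm. Math. Phys. 294 (2010).

[BG] G. Borot, A. Guionnet, *Asymptotic expansion of β matrix models in the one-cut regime*, arXiv:1107.1167; *… in the multi-cut regime*, Forum Math. Sigma 12 (2024), e13.

[BI] P. Bleher, A. Its, *Asymptotics of the partition function of a random matrix model*, Ann. Inst. Fourier 55 (2005), 1943–2000.

[BWW] N. Berestycki, C. Webb, M. D. Wong, *Random Hermitian matrices and Gaussian multiplicative chaos*, Probab. Theory Related Fields 172 (2018).

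[CCG] M. Cafasso, T. Claeys, M. Girotti, *Fredholm determinant solutions of the Painlevé II hierarchy and gap probabilities of determinantal point processes*, IMRN (2021).

[CFWW] C. Charlier, B. Fahs, C. Webb, M. D. Wong, *Asymptotics of Hankel determinants with a multi-cut regular potential and Fisher–Hartwig singularities*, arXiv:2111.08395.

[CGM] T. Claeys, T. Grava, K. McLaughlin, *Asymptotics for the partition function in two-cut random matrix models*, Comm. Math. Phys. 339 (2015).

[Ch] C. Charlier, *Asymptotics of Hankel determinants with a one-cut regular potential and Fisher–Hartwig singularities*, arXiv:1706.03579.

[Cl] T. Claeys, *Pole-free solutions of the first Painlevé hierarchy and non-generic critical behavior for the KdV equation*, arXiv:1107.0214.

[DDL] D. Dai, J.-H. Du, C. Lu, *Asymptotics of Hankel determinants for potentials with singular edge points*, arXiv:2609.26412.

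[DIW] D. Dai, M. E. H. Ismail, X.-S. Wang, *Asymptotics of partition functions in a fermionic matrix model and of related q-polynomials*, arXiv:1808.01193.

[DKM] P. Deift, T. Kriecherbauer, K. McLaughlin, *New results on the equilibrium measure for logarithmic potentials in the presence of an external field*, J. Approx. Theory 95 (1998).

[DKMVZ] P. Deift, T. Kriecherbauer, K. McLaughlin, S. Venakides, X. Zhou, *Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory*, Comm. Pure Appl. Math. 52 (1999), 1335–1425.

[DST] R. Dijkgraaf, A. Sinkovics, M. Temürhan, *Matrix models and gravitational corrections*, arXiv:hep-th/0211241.

[EM] N. Ercolani, K. McLaughlin, *Asymptotics of the partition function for random matrices via Riemann–Hilbert techniques and applications to graphical enumeration*, IMRN (2003).

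[FIK] A. Fokas, A. Its, A. Kitaev, *The isomonodromy approach to matrix models in 2D quantum gravity*, Comm. Math. Phys. 147 (1992).

[IIKS] A. Its, A. Izergin, V. Korepin, N. Slavnov, *Differential equations for quantum correlation functions*, Int. J. Mod. Phys. B 4 (1990).

[KM] A. Kuijlaars, M. Y. Mo, *The global parametrix in the Riemann–Hilbert steepest descent analysis for orthogonal polynomials*, Comput. Methods Funct. Theory 11 (2011).

[SS] M. N. Sempé, G. A. Silva, *Fermionic matrix models and bosonization*, arXiv:2112.14270.

[T] M. Tierz, *Polynomial solution of quantum Grassmann matrices*, arXiv:1703.02454.

[TW] C. Tracy, H. Widom, *Level-spacing distributions and the Airy kernel*, Comm. Math. Phys. 159 (1994).
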